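\documentclass[10pt,fleqn]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1in]{geometry}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbb R}}
\def\N{{\mathcal N}}
\def\HH{{\mathcal H}^{n-2}}
\def\ve{\varepsilon}
\def\na{\nabla}
\def\p{\partial}
\def\O{\Omega}
\def\dist{\operatorname{dist}}
\def\div{\operatorname{div}}
\def\loc{\mathrm{loc}}
\def\res{\llcorner}

\title{Vortices without symmetry: critical points of Ginzburg-Landau type energies with a nonpositively curved well, in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study arbitrary critical points of $\int[|\na u|^2/2+W(u)/\ve^2]$ in dimension $n\ge2$. The potential $W$ has no symmetry and vanishes on a closed manifold $\N$ of nonpositive curvature, for instance a loop. We prove an $\eta$-ellipticity theorem with the optimal constant, namely $\ell^2/4\pi$, where $\ell$ is the systole of $\N$. It follows that, in the logarithmic regime, the potential energy is locally bounded and the vortices converge to a rectifiable set of codimension two. This set carries a stationary varifold when $\N$ is a loop or a flat torus. For a suitable flat three-manifold it can be a round circle, and so stationarity fails in general.
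\end{abstract}

\section{Statement of the problem}

Let $\O\subset\R^n$ be open, with $n\ge2$, and let $W:\R^N\to[0,\infty)$ be a smooth potential whose zero set is a closed manifold $\N$. We are interested in the limit $\ve\to0$ of critical points of
\begin{equation}
E_\ve(u;\O)=\int_\O e_\ve(u),\qquad e_\ve(u)=\frac12|\na u|^2+\frac{W(u)}{\ve^2},
\end{equation}
that is, of solutions of
\begin{equation}\label{EL}
\Delta u=\frac1{\ve^2}\na W(u)\quad\text{in }\O,
\end{equation}
when the energy is of order $|\log\ve|$. Neither minimality nor stability is assumed.

For the Ginzburg-Landau (GL) potential $W(u)=(1-|u|^2)^2/4$ on $\R^2$, the planar theory is due to Bethuel, Brezis and H\'elein \cite{bbh}. In higher dimensions the central result is the $\eta$-ellipticity theorem of Lin and Rivi\`ere \cite{lr} (for $n=3$) and of Bethuel, Brezis and Orlandi \cite{bbo}: a solution with energy at most $\eta|\log\ve|$ in the unit ball has no vortex near the center. It implies that the vortices converge to a stationary varifold of codimension two. Bethuel, Orlandi and Smets \cite{bos} bounded the potential energy. Pigati and Stern \cite{ps} found the least density of the varifold, by showing that the density lies in $\{\pi\}\cup[2\pi,\infty)$.

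This theory is built on the conservation law $\div(u\times\na u)=0$ and on a Hodge decomposition of $u\times\na u$. The conservation law is lost when $W$ is not rotation invariant. Mironescu and Shafrir \cite{ms} showed how to do without it in star-shaped planar domains, when $\N$ is a loop. For other manifolds the Hodge decomposition is lost too, an obstacle stressed in \cite{cfw}. The existing results treat either solutions with bounded energy (Lin and Wang \cite{lw}), or minimizers, for which comparison maps are available. For the latter, see Monteil, Rodiac and Van Schaftingen \cite{mrv} when $n=2$, and Canevari \cite{can}, Canevari and Orlandi \cite{co}, and Canevari, Fu and Wang \cite{cfw} when $n\ge3$. We know of no $\eta$-ellipticity theorem for general solutions without symmetry when $n\ge3$, even for a loop.

We prove such a theorem, with the optimal constant, for all nonpositively curved $\N$. The argument has three ingredients.
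\begin{enumerate}
\item A choice of center and scale at which the solution is either almost homogeneous, or looks like one flat filament whose deviation from homogeneity is maximal (Proposition \ref{find}).
\item A rigidity result: the second situation cannot occur if the loop around the filament is contractible in $\N$ (Proposition \ref{rigid}).
\item An average over segments that avoid the vortices, which excludes the first situation (Lemma \ref{rays}). It is a relative of the good rays of \cite{ms}.
\end{enumerate}

Our assumptions are the following:
\begin{gather}
\N=W^{-1}(\{0\})\text{ is a closed connected smooth submanifold of }\R^N,\quad \dim\N\ge1,\label{h1}\\
W(q)\ge c\dist^2(q,\N)\text{ near }\N,\text{ for some }c>0,\label{h2}\\
\N\text{ has nonpositive sectional curvature}.\label{h3}
\end{gather}
Condition \eqref{h3} is void for a loop. By Nash's theorem, every closed connected manifold of nonpositive curvature is the well of such a potential. We fix $R_0>\max_\N|q|$. By a \emph{solution} we always mean a smooth solution of \eqref{EL} with $|u|\le R_0$. For the Dirichlet problem with data bounded by $R_0$, this bound follows from the maximum principle if
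\begin{equation}\label{h4}
q\cdot\na W(q)\ge0\quad\text{for }|q|\ge R_0.
\end{equation}
Let $\omega$ be the volume of the unit ball of $\R^{n-2}$ (with $\omega=1$ if $n=2$). Let $\ell>0$ be the least length of a noncontractible loop in $\N$, and set
\[
\kappa:=\frac{\ell^2}{4\pi}.
\]

\begin{theorem}\label{main}
Assume \eqref{h1}--\eqref{h3} and let $0<\theta_0<\kappa$. There exist $\ve_0,r_0,C>0$, depending only on $n$, $W$, $R_0$ and $\theta_0$, such that every solution in $B_1\subset\R^n$ with $\ve<\ve_0$ and
\[
E_\ve(u;B_1)\le\theta_0\,\omega\,|\log\ve|
\]
satisfies
\[
\sup_{B_{r_0}}e_\ve(u)\le C\,E_\ve(u;B_1).
\]
\end{theorem}

Rescaling gives a Liouville theorem.

\begin{corollary}
A bounded solution of $\Delta u=\na W(u)$ in $\R^n$ with
$\displaystyle\liminf_{R\to\infty}\frac{E_1(u;B_R)}{\omega R^{n-2}\log R}<\kappa$
is constant.
\end{corollary}

The constant $\kappa$ cannot be increased. Indeed, assume \eqref{h4} and minimize $E_\ve$ in a disc, with a shortest noncontractible geodesic as boundary datum. By \cite{mrv}, the energy is $\kappa|\log\ve|+O(1)$ and, along a subsequence, it stays bounded away from finitely many interior points. Rescale around a point where it concentrates, and add $n-2$ dummy variables. This contradicts the conclusion of Theorem \ref{main} for any $\theta_0>\kappa$. Nor can \eqref{h3} be dropped: for $\N=\mathbb S^{n-1}$ and $n\ge3$, the radial vortex has bounded energy and vanishes at the origin.

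\begin{theorem}\label{conc}
Assume \eqref{h1}--\eqref{h3}. Let $u_k$ be solutions in $\O$, with $\ve_k\to0$ and $E_{\ve_k}(u_k;\O)\le M|\log\ve_k|$, such that $e_{\ve_k}(u_k)\,dx/|\log\ve_k|\rightharpoonup\mu$. Then:
\begin{enumerate}
\item $\mu=e_*\,dx+\theta\,\HH\res\Sigma$, where $\Sigma$ is closed in $\O$ and countably $(n-2)$-rectifiable, $\theta\ge\kappa$ on $\Sigma$, and $e_*$ is locally bounded in $\O\setminus\Sigma$.
\item For every small $\delta>0$, the sets $\{\dist(u_k,\N)\ge\delta\}$ converge to $\Sigma$ in $\O$, in the sense of Kuratowski.
\item $\displaystyle\sup_k\int_K\frac{W(u_k)}{\ve_k^2}<\infty$ for every compact $K\subset\O$.
\item The varifold $(\Sigma,\theta)$ is stationary in $\O$ if $e_*=0$. It is always stationary if $\N$ is a loop or a flat torus.
\end{enumerate}
\end{theorem}

The restriction in the last item is not an artifact of the proof. When $\pi_1(\N)$ is not abelian, the diffuse part of the energy can hold a filament in a curved position.

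\begin{theorem}\label{ring}
There is a closed flat three-manifold $\N$ with the following property. For every $W$ satisfying \eqref{h1}, \eqref{h2} and \eqref{h4} with well $\N$, there are solutions as in Theorem \ref{conc}, in a solid torus $\O\subset\R^3$, for which $\Sigma$ is a round circle. In particular, $(\Sigma,\theta)$ is not stationary.
\end{theorem}

Finally, we return to the setting of \cite{ms}, now in dimension $n\ge3$. No energy bound is imposed on the solutions.

\begin{theorem}\label{dir}
Let $\O\subset\R^n$, $n\ge3$, be smooth, bounded and strictly star-shaped. Let $\N$ be a loop of length $2\pi$, and assume \eqref{h1}, \eqref{h2} and \eqref{h4}. Let $g_\ve:\p\O\to\overline B_{R_0}$ be smooth, with
\[
\int_{\p\O}\Big[|\na g_\ve|^2+\frac{W(g_\ve)}{\ve^2}\Big]\le M|\log\ve|,\qquad\int_{\p\O}|\na g_\ve|\le M.
\]
Let $u_\ve$ solve \eqref{EL} with $u_\ve=g_\ve$ on $\p\O$. Then $E_\ve(u_\ve;\O)\le C|\log\ve|$ and, along a subsequence:
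\begin{enumerate}
\item $\mu=\theta\,\HH\res\Sigma$ is a stationary rectifiable varifold in $\O$, with $\theta\ge\pi$.
\item $u_\ve\to u_*$ in $C^{1,\alpha}_\loc(\O\setminus\Sigma)$ for $\alpha<1$, and weakly in $W^{1,p}_\loc(\O)$ for $1<p<n/(n-1)$.
\item $u_*$ is a harmonic map from $\O\setminus\Sigma$ into $\N$.
\end{enumerate}
\end{theorem}

For the GL potential, Theorem \ref{main} essentially follows from \cite{bbo,ps}; our proof uses neither paper. We do not obtain the gap $(\pi,2\pi)$ of \cite{ps}. We also do not study $\Sigma$ at $\p\O$, or the equation for $u_*$ across $\Sigma$.

Several ideas in the proof have precedents. The convexity of the distance in the universal cover is used as in Schoen and Yau \cite{sy}. The splitting of cones is Federer's dimension reduction, and the harmonic height function of Section \ref{s4} is the one of De Giorgi and Allard. Pohozaev identities across a filament appear in \cite{ps}, and in the neck analysis of Naber and Valtorta \cite{nv}.

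Section \ref{s2} collects local estimates. Section \ref{s3} contains two consequences of convexity. Section \ref{s4} proves the rigidity result for blow-ups without vortices. The four theorems are proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

Unless otherwise indicated, $c$ and $C$ depend only on $n$, $W$ and $R_0$. We assume $\ve\le1/2$ and write
\[
L=|\log\ve|,\quad V=W(u)/\ve^2,\quad e=e_\ve(u),\quad E(A)=\int_Ae,\quad t=\dist(u,\N).
\]
By \eqref{h1}, \eqref{h2} and rescaled elliptic estimates,
\begin{equation}\label{basic}
ct^2\le W(u)\le Ct^2,\qquad|\na W(u)|\le Ct,\qquad|\na u|\le C/\ve,
\end{equation}
the last bound holding at distance at least $\ve$ from the boundary.

\subsection{Coordinates near the well}

Fix $\delta_0>0$ so small that, in the closed $2\delta_0$-neighborhood of $\N$, the nearest point projection $\Pi$ is smooth and $(q-\Pi q)\cdot\na W(q)\ge c|q-\Pi q|^2$. Extend $\Pi$ to a smooth map of $\R^N$ into itself, and set
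\[
v=\Pi(u),\qquad\sigma=u-v.
\]
Where $t<\delta_0$, the map $v$ is $\N$-valued. There we denote by $\tau$ its tension field, the tangential part of $\Delta v$.

\begin{lemma}
In $\{t<\delta_0\}$ we have
\begin{gather}
|\tau|\le C\big(|\na\sigma||\na u|+t|\na u|^2+V\big),\label{tau}\\
\tfrac12\Delta|\sigma|^2\ge|\na\sigma|^2+c\,t^2/\ve^2-Ct|\na u|^2.\label{sig}
\end{gather}
Every solution in $B_2$ satisfies
\begin{equation}\label{sig2}
\int_{B_1}|\na\sigma|^2\le C\int_{B_2}\big(t|\na u|^2+V\big).
\end{equation}
\end{lemma}

\begin{proof}
The symmetric matrix $D^2W(v)$ vanishes on $T_v\N$, so its range is normal. Also, $D\Pi(u)$ vanishes on the normal space at $v$. Hence $|D\Pi(u)\na W(u)|\le Ct^2$. In the formula
\[
\Delta v=D\Pi(u)\Delta u+D^2\Pi(u)(\na u,\na u),
\]
the last term differs from the normal vector $D^2\Pi(v)(\na v,\na v)$ by $O(|\na\sigma||\na u|+t|\na u|^2)$. This gives \eqref{tau}.

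Next, $\frac12\Delta|\sigma|^2=\na\sigma\cdot\na u+\sigma\cdot\Delta u$, and $\na\sigma\cdot\na v=-\sigma\cdot\Delta v=O(t|\na v|^2)$. This gives \eqref{sig}.

Where $t\ge\delta_0$ we have $V\ge c/\ve^2$. By \eqref{basic} and \eqref{sig}, the inequality $|\na\sigma|^2\le\frac12\Delta|\sigma|^2+C(t|\na u|^2+V)$ therefore holds in all of $B_{3/2}$. Multiplying it by a cutoff and using $|\sigma|^2\le CV$ yields \eqref{sig2}.
\end{proof}

\subsection{Monotonicity and small energy}

Multiplying \eqref{EL} by $X\cdot\na u$, with $X$ a compactly supported vector field, gives
\begin{equation}\label{stat}
\int e\,\div X-\sum_{i,j}\p_iX_j\,\p_iu\cdot\p_ju=0.
\end{equation}
Define the density ratio and the deviation from homogeneity by
\[
\Theta(b,r)=\frac{E(B_r(b))}{\omega r^{n-2}},\qquad
D(b,r)=r^{2-n}\int_{B_r(b)}\Big[V+\frac{|(x-b)\cdot\na u|^2}{r^2}\Big]dx.
\]
From \eqref{stat} one obtains the usual monotonicity formula
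\begin{equation}\label{mono}
\omega\,\p_r\Theta(b,r)=r^{2-n}\int_{\p B_r(b)}|\p_ru|^2+2r^{1-n}\int_{B_r(b)}V.
\end{equation}
Treating $B_{\lambda r}(b)$ separately, we deduce that for $0<\lambda<1$
\begin{equation}\label{drop}
D(b,r)\le C\big(\Theta(b,2r)-\Theta(b,\lambda r)\big)+C\lambda^n\Theta(b,r).
\end{equation}

We also have $\Delta e=|\na^2u|^2+2\ve^{-2}D^2W(u)(\na u,\na u)+\ve^{-4}|\na W(u)|^2$. Where $t<\delta_0$, $D^2W(u)\ge-Ct$ and $|\na W(u)|\ge ct$. Elsewhere $e\ge c/\ve^2$. In both cases $-\Delta e\le Ce^2$. By the argument of Schoen \cite{sch} and Chen and Struwe \cite{cs}, this inequality and \eqref{mono} give $\eta_0>0$ such that
\begin{equation}\label{small}
\Theta(b,r)\le\eta_0\quad\Longrightarrow\quad\sup_{B_{r/2}(b)}e\le Cr^{-2}\Theta(b,r).
\end{equation}

\subsection{Estimates away from the bad set}

The \emph{bad set} of a solution is
\[
Z=\{e\ge\ve^{-1/4}\}.
\]

\begin{lemma}\label{off}
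For small $\ve$ the following hold.
\begin{enumerate}
\item If $1\le H\le\ve^{-1/4}$ and $e\le H$ in $B_{\sqrt\ve}(b)$, then $t\le C\ve^2H$, $|\na\sigma|\le C\ve H$ and $|\Delta u|\le CH$ at $b$. In particular, at distance at least $\sqrt\ve$ from $Z$ and from the boundary,
\begin{equation}\label{neg}
|\na u|\le C\ve^{-1/8},\qquad|\na\sigma|+|\tau|\le C\ve^{5/8},\qquad V\le C\ve^{3/2}.
\end{equation}
\item If $\sqrt\ve\le r\le1$ and $B_{2r}(b)\subset\O\setminus Z$, then
\begin{equation}\label{mean}
e(b)\le Cr^{-n}E(B_r(b))+C\ve^{1/2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In $B_{\sqrt\ve}(b)$ we have $t\le C\ve^{7/8}<\delta_0$. By \eqref{sig}, $\ve^2\Delta t^2\ge ct^2-C\ve^4H^2$ there. Comparison with an exponential barrier gives $t\le C\ve^2H$ in $B_\ve(b)$. In this ball $|\Delta u|+|\Delta\sigma|\le CH$. The interior gradient estimate then gives $|\na\sigma(b)|\le C\ve H$, and \eqref{neg} follows from \eqref{tau}.

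By \eqref{h3} and Bochner's formula,
\[
\tfrac12\Delta|\na v|^2\ge\div(\tau\cdot\na v)-|\tau|^2\quad\text{in }B_r(b).
\]
The solution of the Poisson equation with this right-hand side and zero boundary values is $O(\ve^{1/2})$, by \eqref{neg}. Since $e=\frac12|\na v|^2+O(\ve^{1/2})$, the mean value inequality gives \eqref{mean}.
\end{proof}

\begin{definition}\label{bu}
Let $U_k$ be solutions in a fixed ball $B_R$, with $\ve_k\to0$. A \emph{blow-up sequence} is a sequence $u_k(x)=U_k(x_k+s_kx)$, where $x_k$ belongs to the bad set of $U_k$, $x_k\to0$, $s_k\to0$ and $|\log s_k|=o(L_k)$.
\end{definition}

The map $u_k$ is a solution with parameter $\ve_k/s_k$, and we compute $e,V,\Theta,D$ with this parameter. However, $\ve$ and $L$ keep their original meaning, and $Z_k\ni0$ denotes the rescaled bad set of $U_k$. Rescaling only decreases the errors. Thus \eqref{neg} and \eqref{mean} hold for $u_k$ on any compact set that stays at a positive distance from $Z_k$. We often omit the index $k$.

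\subsection{Bad discs}

We recall the construction of Jerrard \cite{jer} and Sandier \cite{san}; see \cite{mrv} for general wells.

\begin{lemma}\label{discs}
Let $0<\delta\le\delta_0$. Consider maps $w$ from a fixed planar disc into $\overline B_{R_0}$, with $|\na w|\le C_1/\ve$ and $E_\ve(w)\le C_1L$. Assume that $\{\dist(w,\N)\ge\delta\}$ stays in a fixed compact subset of the disc. For small $\ve$, this set is covered by discs with disjoint closures, each meeting the set, whose radii have sum at most $1/L$, and with the following property. Every disc on whose boundary $\Pi(w)$ is noncontractible carries an energy at least $(1-C\delta-o(1))\kappa L$.
\end{lemma}

\begin{proof}
By the gradient bound, the set is covered by $O(L)$ discs of radius $\ve$ centered in it. Whenever two closed discs meet, replace them by one that contains both and whose radius is the sum of the radii. Between these mergings, dilate all discs at the same exponential rate. Stop when the sum of the radii is $1/L$.

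A final disc with noncontractible boundary contains, at every earlier time, a disc with noncontractible boundary. If the latter has radius $r$, its boundary carries an energy at least $(1-C\delta)\ell^2/(4\pi r)$. Integrating in time gives the lower bound $(1-C\delta)\kappa\log(c'/(L^2\ve))$, with $c'$ independent of $\ve$.
\end{proof}

\section{Two consequences of convexity}\label{s3}

Let $d$ be the distance in the universal cover $\widetilde\N$. By \eqref{h3}, $d$ is convex on $\widetilde\N\times\widetilde\N$. Moreover, $d^2/2$ is smooth, and its Hessian in each variable dominates the metric. We denote lifts of $v$ by $\tilde v$.

\subsection{A bound for the angular energy}

Let $P\subset\R^n$ be a linear subspace of codimension $j\ge2$. Write $x=(y,z)\in P\times P^\perp$ and $\rho=|z|$. Let $\na_S$ be the gradient along the spheres on which $y$ and $\rho$ are constant, so that
\[
|\na u|^2=|\na_yu|^2+|\p_\rho u|^2+|\na_Su|^2.
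\]

Consider a blow-up sequence for which $Z_k$ accumulates only on $P$. On each compact subset of $\R^n\setminus P$, $v_k$ is $\N$-valued for large $k$. We say that the sequence is \emph{without vortices} if $j\ge3$, or if $j=2$ and the loops $v_k|_{\{y=0,\,\rho=1\}}$ are contractible for all large $k$. In this case $v_k$ lifts on $\{|y|<R,\ 1/R<\rho<R\}$, for each $R$ and all large $k$.

\begin{lemma}\label{ang}
Consider a blow-up sequence without vortices, and let $\zeta=\zeta(y,\rho)\in C_c^\infty(\R^n\setminus P)$. For large $k$,
\[
\int\zeta^2|\na_Su|^2\le C\int\rho^2|\na\zeta|^2\big(|\na_yu|^2+|\p_\rho u|^2\big)+C_\zeta\,\ve^{1/2}.
\]
\end{lemma}

\begin{proof}
With averages over $\xi,\xi'\in\mathbb S^{j-1}$, set
\[
\Phi(y,\rho)=\frac12\fint\!\!\fint d^2\big(\tilde v(y,\rho\xi),\tilde v(y,\rho\xi')\big),\qquad A(y,\rho)=\fint|\na_Sv|^2(y,\rho\xi).
\]
Apply to the integrand of $\Phi$ the operator
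\[
\Delta_y+\p_\rho^2+\frac{j-1}\rho\,\p_\rho+\rho^{-2}(\Delta_\xi+\Delta_{\xi'}).
\]
The Hessian terms coming from $y$ and $\rho$ are nonnegative. Those coming from $\xi$ and $\xi'$ dominate the two angular energies. The remaining terms involve $\tau$, and are $O(\ve^{1/2})$ by \eqref{neg}. Averaging gives $\Delta\Phi\ge2A-C_\zeta\ve^{1/2}$ on the support of $\zeta$.

Integration along great circles gives $\Phi\le C\rho^2A$. Consequently
\[
|\na\Phi|\le C\rho A^{1/2}\Big(\fint|\na_yv|^2+|\p_\rho v|^2\Big)^{1/2}.
\]
Multiply the inequality for $\Delta\Phi$ by $\zeta^2$, integrate by parts and use Young's inequality. Finally, \eqref{neg} allows us to replace $v$ by $u$.
\end{proof}

\subsection{Almost homogeneous solutions}

In the next lemma vortices are allowed, so $v$ need not have a lift. We lift it along segments and average over their origin.

\begin{lemma}\label{rays}
Let $u$ be a solution in $B_{20}$. If $K\ge1+|\log\ve|$ and $E(B_{20})\le K$, then
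\[
E(B_{1/2})\le CK^3D(0,20)^{1/4}.
\]
\end{lemma}

\begin{proof}
Write $D=D(0,20)$, so that $D\le CK$. By \eqref{basic}, $\|\ve e\|_{L^2(B_4)}^2\le CK$ and $t\le C\ve V^{1/2}$. The Cauchy-Schwarz inequality, \eqref{sig2} and \eqref{tau} give
\begin{equation}\label{r1}
\int_{B_1}\big(V+|\na\sigma|^2\big)\le C(DK)^{1/2},\qquad\int_{B_1\cap\{t<\delta_0\}}|\tau|\le CD^{1/4}K^{3/4}.
\end{equation}

For $f\ge0$, $x\in B_1$ and $b$ in the unit ball $B'$ centered at $(3,0,\dots,0)$, set
\[
\langle f\rangle(x,b)=\int_0^1f(x+s(b-x))\,ds,\qquad If(x)=\int_{B_4}\frac{f(x')}{|x-x'|^{n-1}}\,dx'.
\]
Then $\fint_{B'}\langle f\rangle\,db\le C\,If(x)$. We need two bounds for $I$. Decompose $B_4$ into dyadic annuli around $x$, using \eqref{mono} down to the radius $\ve$ and \eqref{basic} below it. This gives
\begin{equation}\label{r2}
I|\na u|\le CK^{3/2}\quad\text{in }B_1.
\end{equation}
Next, $\int_{B_1}|x-x'|^{1-n}|x-x''|^{1-n}dx\le C\int_{|x'-x''|}^9r^{1-n}dr$ for $x',x''\in B_4$. Hence, by \eqref{mono},
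\begin{equation}\label{r3}
\int_{B_1}(IV)^2\le C\int_{B_4}V(x')\int_0^9r^{1-n}\int_{B_r(x')}V\ dr\,dx'\le CDK.
\end{equation}

Let $\beta:\R^N\to[0,1]$ be smooth, with $\beta=0$ where $\dist(\cdot,\N)\le\delta_0/4$ and $\beta=1$ where $\dist(\cdot,\N)\ge\delta_0/2$. The function $g=\beta(u)/\ve$ satisfies $g\le C\ve V$ and $|\na g|\le CV$. If the segment $[b,x]$ meets $\{t\ge\delta_0\}$, then $\langle g\rangle\ge2c_1$ for some $c_1>0$, by \eqref{basic}. Take a smooth $\chi_0$ with values in $[0,1]$, with $\chi_0(0)=1$ and $\chi_0=0$ on $[c_1,\infty)$. The cutoff $\chi=\chi_0(\langle g\rangle)$ satisfies
\begin{equation}\label{r4}
1-\chi\le C\ve\langle V\rangle,\qquad|\na_x\chi|\le C\langle V\rangle.
\end{equation}

Fix $b$. The set of points $x$ with $[b,x]\subset\{t<\delta_0\}$ is open and star-shaped, and it contains the support of $\chi(\cdot,b)$. So $v$ lifts there, and $d_b:=d(\tilde v,\tilde v(b))\le C\langle|\na u|\rangle$. Let $\lambda=C_2K^{3/2}$, with $C_2$ large. By \eqref{r2}, \eqref{r4} and Chebyshev's inequality,
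\begin{equation}\label{r5}
\fint_{B'}\chi\,\mathbf 1_{\{d_b\le\lambda\}}\,db\ge\frac12-C\ve\,IV(x)\quad\text{for }x\in B_1.
\end{equation}

The function $\phi=(\lambda^2+d^2(\cdot,\tilde v(b)))^{1/2}$ is $1$-Lipschitz on $\widetilde\N$, and its Hessian is at least $\lambda^2/\phi^3$. Therefore
\[
\Delta(\phi\circ\tilde v)\ge\frac1{3\lambda}|\na v|^2\mathbf 1_{\{d_b\le\lambda\}}-|\tau|.
\]
Multiply by $\zeta\chi$, where $\zeta$ is a radial cutoff supported in $B_1$ and equal to $1$ on $B_{1/2}$. Since $|\na\zeta\cdot\na v|\le C|x\cdot\na u|$, we get
\[
\frac1{3\lambda}\int_{B_{1/2}}\chi\,\mathbf 1_{\{d_b\le\lambda\}}|\na v|^2\le C\int_{B_1}\big(|x\cdot\na u|+\langle V\rangle|\na u|\big)+\int_{B_1\cap\{t<\delta_0\}}|\tau|.
\]
Average in $b$ and use \eqref{r1}, \eqref{r3} and \eqref{r5}:
\[
\int_{B_{1/2}}|\na v|^2\le C\lambda\big(D^{1/2}K+D^{1/4}K^{3/4}\big)+C\int_{B_1}\ve e\,IV\le CK^3D^{1/4}.
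\]
Together with \eqref{r1}, this proves the lemma.
\end{proof}

\section{Asymptotic behavior of blow-ups without vortices}\label{s4}

In this section $P=\R^{n-2}\times\{0\}$ and $dy=\HH\res P$. Latin indices refer to $y$, Greek indices refer to $z\in\R^2$, and $\mathbf e_i,\mathbf e_\alpha$ are the coordinate vectors. When $n=2$, $dy$ is a Dirac mass and the terms involving $y$ are absent.

\begin{proposition}\label{rigid}
No blow-up sequence satisfies all of the following, where $a_k=D(0,1)$ and $\Lambda_k>0$.
\begin{enumerate}
\item[(i)] $Z_k\to P$ in the sense of Kuratowski, the sequence is without vortices, and $e\,dx/\Lambda_k\rightharpoonup dy$.
\item[(ii)] $a_k\ge L_k^{-13}$ and $a_k/\Lambda_k\to0$.
\item[(iii)] $\limsup_kD(b_k,s)/a_k\le1$ for every $s>0$ and every bounded sequence $b_k\in Z_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that such a sequence exists. We pass to subsequences freely. By (ii), all the errors in \eqref{neg}, \eqref{mean} and Lemma \ref{ang} are $o(a)$.

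Choose $b_k^i\in Z_k$ with $b^i_k\to\mathbf e_i$. After rotations tending to the identity, we may assume that $b_k^i\in P$. Since $b^i_k\cdot\na u=x\cdot\na u-(x-b^i_k)\cdot\na u$, conditions (i) and (iii) show that
\[
p_i=\frac{\p_{y_i}u}{\sqrt a},\qquad h=\frac{z\cdot\na_zu}{\sqrt a},\qquad w_\alpha=\frac{\p_{z_\alpha}u}{\sqrt\Lambda}
\]
are bounded in $L^2_\loc(\R^n)$, and that $V/a$ is bounded in $L^1_\loc(\R^n)$.

\smallskip
\emph{Step 1. Bounds away from $P$.} By Lemma \ref{ang} and \eqref{mean}, $e/a$ is bounded on compact subsets of $\R^n\setminus P$. We claim that, with $C$ independent of the compact set $K\subset\R^n\setminus P$,
\begin{equation}\label{pt}
\limsup_k\,\sup_K\,\rho^2e/a\le C.
\end{equation}
Let $b\in P$ and $s>0$, and let $K'\subset B_{3s}(b)\setminus P$ be compact. Apply (iii), with radius $4s$, at points of $Z_k$ tending to $b$ and to $b+s\mathbf e_i$. Since $e/a$ is bounded on $K'$, we may replace these centers by their limits. We find
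\[
\limsup_k\frac1a\int_{K'}\big(s^2|\na_yu|^2+\rho^2|\p_\rho u|^2\big)\le Cs^n.
\]
Lemma \ref{ang}, with a cutoff at scale $s$, now gives $\limsup E(B_{s/2}(b,z))/a\le Cs^{n-2}$ whenever $|z|=s$. Then \eqref{mean} gives \eqref{pt}.

Let $\mathcal Y$, $\mathcal R$, $\mathcal A$ be the weak-$*$ limits in $L^\infty_\loc(\R^n\setminus P)$ of $|\na_yu|^2/a$, $|\p_\rho u|^2/a$, $|\na_Su|^2/a$. Let $\mathcal E$ be their sum. By \eqref{pt} and Lemma \ref{ang}, $\int\zeta^2\mathcal A\le C\int|\na\zeta|^2$. As $P$ has codimension two, cutting off at distance $s$ from $P$ costs a Dirichlet integral that is locally bounded, uniformly in $s$. Together with the bound for the $p_i$, this gives
\begin{equation}\label{L1}
\mathcal A+\mathcal Y\in L^1_\loc(\R^n).
\end{equation}

\emph{Step 2. The height function.} For $F,G$ among $p_i,h,w_\alpha$, let $[F,G]$ be the restriction to $P$ of the weak limit of the measures $F\cdot G\,dx$. We extend the bracket bilinearly to combinations with coefficients continuous in $y$. It is positive semidefinite, and we write $[F]=[F,F]$. By Step 1 and (ii), $w_\alpha\to0$ away from $P$, so the limit of any product containing $w_\alpha$ is carried by $P$. By \eqref{neg}, so is the limit $\nu$ of $V\,dx/a$.

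Fix a smooth nonincreasing $\phi$, with $\phi=1$ on $[0,1/2]$, $\phi=0$ on $[3,\infty)$ and $\phi'<0$ on $[1,2]$. Let $\psi\in C^\infty_c(P)$. We use \eqref{stat} with $X=\phi(\rho)Y$, for three choices of $Y$. The terms containing $\phi'$ are $O(a)$.

Take $Y=\psi z_\beta\mathbf e_\alpha$ and divide by $\Lambda$. By (i),
\begin{equation}\label{ww}
[w_\alpha,w_\beta]=\delta_{\alpha\beta}\,dy.
\end{equation}
By the Cauchy-Schwarz inequality, $[h,w_\alpha]=f_\alpha\,dy$ and $[p_i,w_\alpha]=q_{i\alpha}\,dy$, with $f_\alpha,q_{i\alpha}\in L^2_\loc(P)$.

Take $Y=\psi\mathbf e_\alpha$ and divide by $\sqrt{a\Lambda}$. We find $\sum_i\p_iq_{i\alpha}=0$.

Take $Y=\psi z_\alpha\mathbf e_i-\frac12\rho^2\p_i\psi\,\mathbf e_\alpha$, which is divergence free. Up to its sign, and divided by $\sqrt{a\Lambda}$, its contribution to the integrand of \eqref{stat} is $\phi$ times
\[
\psi\,p_i\cdot w_\alpha-\p_i\psi\,h\cdot w_\alpha+\sqrt{a/\Lambda}\;z_\alpha\sum_l\p_l\psi\,p_l\cdot p_i-\frac{\rho^2}2\sum_l\p_l\p_i\psi\,p_l\cdot w_\alpha.
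\]
The last two terms disappear in the limit, so $q_{i\alpha}=-\p_if_\alpha$. Hence $f=(f_1,f_2)$ is harmonic on $P$. Writing $f\cdot w=\sum f_\alpha w_\alpha$, we have
\begin{equation}\label{orth}
[h-f\cdot w,w_\alpha]=0,\qquad[p_i+\p_if\cdot w,w_\alpha]=0.
\end{equation}

\emph{Step 3. There is a single sheet.} We claim that
\begin{equation}\label{sheet}
[h-f\cdot w]=0.
\end{equation}
Let $b\in P$, and take $b_k=(y_k,z_k)\in Z_k$ with $b_k\to b$. With $\xi_k=\sqrt{\Lambda/a}\,z_k$,
\[
(x-b_k)\cdot\na u/\sqrt a=(y-y_k)\cdot p+h-\xi_k\cdot w.
\]
The left-hand side is bounded in $L^2_\loc$ by (iii). So $\xi_k$ is bounded by \eqref{ww}, and we may assume $\xi_k\to\xi$. Passing to the limit in (iii) gives $[(y-b)\cdot p+h-\xi\cdot w](B_s(b))\le s^n$. By \eqref{ww} and \eqref{orth}, $[h-\xi\cdot w]=[h-f\cdot w]+|f-\xi|^2dy$. Therefore
\[
[h-f\cdot w](B_s(b))\le2s^n+2s^2\sum_i[p_i](B_s(b)).
\]
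Cover a bounded subset of $P$ by $O(s^{2-n})$ such balls with bounded overlap. Its measure is then $O(s^2)$. Letting $s\to0$ proves \eqref{sheet}.

\smallskip
\emph{Step 4. A Pohozaev identity across the sheet.} Let $\psi\ge0$, and set $\phi_s=\phi(\rho/s)$ and $\chi_s=-\rho\,\p_\rho\phi_s\ge0$. With $X=\psi\phi_sz$, identity \eqref{stat} reads
\[
\int\psi\phi_s\Big(\frac{2V}a+|p|^2\Big)-\int\phi_s\sum_i\p_i\psi\,p_i\cdot h=\frac1a\int\psi\chi_s\big(e-|\p_\rho u|^2\big).
\]
As $k\to\infty$, the right-hand side tends to $\frac12\int\psi\chi_s(\mathcal A+\mathcal Y-\mathcal R)$. Now let $s\to0$. The terms $\mathcal A$ and $\mathcal Y$ disappear by \eqref{L1}. By \eqref{sheet}, $[p_i,h]=-f\cdot\p_if\,dy$. Since $f$ is harmonic, the second term on the left, with its sign, tends to $-\int\psi|\na f|^2dy$. By \eqref{ww} and \eqref{orth}, $[p_i]-|\p_if|^2dy=[p_i+\p_if\cdot w]$. We arrive at
\[
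2\int\psi\,d\nu+\sum_i\int\psi\,d[p_i+\p_if\cdot w]+\frac12\lim_{s\to0}\int\psi\chi_s\mathcal R=0.
\]
All the terms are nonnegative. Using \eqref{L1} once more, we conclude that for every $R$
\begin{equation}\label{van}
\nu=0,\qquad[p_i+\p_if\cdot w]=0,\qquad\lim_{s\to0}\int_{B_R\cap\{s<\rho<2s\}}\mathcal E=0.
\end{equation}

\emph{Step 5. We have $\mathcal E=0$.} By Step 1, the functions $d(\tilde v(x),\tilde v(x'))/\sqrt a$ converge locally uniformly on $(\R^n\setminus P)^2$ to some $d_\infty$. Fix $b\notin P$, and set $F(x)=d_\infty(x,x+b)$. The convexity of $d$ and \eqref{neg} show that $F$ is subharmonic outside the two disjoint planes $P$ and $P-b$. Moreover,
\[
|\na F|^2\le2\big(\mathcal E(x)+\mathcal E(x+b)\big).
\]
By \eqref{pt}, $F\in W^{1,1}_\loc(\R^n)$.

Let $\zeta_s$ be a standard cutoff, equal to $0$ within distance $s$ of the two planes and to $1$ beyond distance $2s$. Then $\na\zeta_s$ is bounded in $L^2_\loc$, and \eqref{van} gives $|\na F||\na\zeta_s|\to0$ in $L^1_\loc$. Hence $F$ is subharmonic in $\R^n$.

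For almost every $x$ the segment $[x,x+b]$ avoids $P$. Then \eqref{pt} gives
\[
F(x)\le C|b|\int_0^1\frac{ds}{\rho(x+sb)}.
\]
So the average of $F$ over any ball of radius $R$ is at most $C|b|/R$. It follows that $F=0$, and thus $d_\infty=0$.

For a fixed $x_*\notin P$ we have, locally in $\R^n\setminus P$,
\[
\tfrac12\Delta d^2(\tilde v,\tilde v(x_*))\ge|\na v|^2-o(a).
\]
Dividing by $a$ and passing to the limit in the sense of distributions gives $\mathcal E=0$.

\smallskip
\emph{Step 6. Conclusion.} We have $x\cdot\na u/\sqrt a=y\cdot p+h$. By \eqref{sheet}, \eqref{van} and Step 5,
\[
\lim_k\frac{D(0,s)}a=s^{-n}\int_{P\cap B_s}|g|^2\,dy,\qquad\text{where }g=f-y\cdot\na f.
\]
By (iii), this quantity is at most $1$ for all $s>0$. Since $g$ is harmonic, it must be a linear function of $y$ (and zero if $n=2$). But the Taylor expansion of $f-y\cdot\na f$ has no linear term. So $g=0$, which contradicts $D(0,1)=a$.
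\end{proof}

\section{General solutions}\label{s5}

\subsection{Every bad point is close to a vortex}

\begin{proposition}\label{find}
Let $U_k$ be solutions in $B_R$, with $\ve_k\to0$ and $E(B_R)\le ML_k$. Assume that $0$ belongs to the bad set of each $U_k$. Then a subsequence has a blow-up sequence such that $Z_k$ accumulates only on a subspace $P$ of codimension two, and the loops $v_k|_{\{y=0,\,\rho=1\}}$ are noncontractible.
\end{proposition}

\begin{proof}
Suppose not. Then any blow-up sequence whose bad sets accumulate only on a subspace of codimension at least two is without vortices. Constants may now depend on $M$ and $R$.

\smallskip
\emph{Step 1. A region of almost constant density.} Consider the compact set of pairs $(x,r)$ with $x\in Z$ and $\ve^{1/16}\le r\le1/L-|x|$. On this set
\begin{equation}\label{range}
\eta_0\le\Theta(x,r)\le CL,
\end{equation}
by \eqref{small} and \eqref{mono}. Let $(x_0,r_0)$ minimize $r^{-1/\sqrt L}\,\Theta(x,r)$ on it, and put $\Lambda=\Theta(x_0,r_0)$. Comparison with the pair $(0,1/L)$ gives $|\log r_0|\le C\sqrt L\log L$.

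Set $T=L^{1/4}$ and $s_0=r_0e^{-3T}$. View pairs $(x,s)$ as points of the hyperbolic upper half-space, and let $m(x,s)$ be the hyperbolic distance to $(x_0,s_0)$. If $m(x,s)\le2T$, then $|x-x_0|\le r_0e^{-T}$ and $r_0e^{-5T}\le s\le r_0e^{-T}$. If in addition $x\in Z$, minimality and \eqref{mono} give
\[
e^{-5T/\sqrt L}\Lambda\le\Theta(x,s)\le(1-e^{-T})^{2-n}\Lambda.
\]
Hence $\Theta(x,s)=(1+o(1))\Lambda$, uniformly for such pairs. Call $(x,s)$ \emph{admissible} if $x\in Z$ and $m(x,s)\le T$.

\smallskip
\emph{Step 2. Blow-ups at admissible pairs are flat.} Consider the blow-up sequence defined by any admissible pairs. By Step 1 and \eqref{drop}, for each $s>0$ and each bounded sequence $b_k\in Z_k$,
\begin{equation}\label{cone}
\Theta(b_k,s)=(1+o(1))\Lambda,\qquad D(b_k,s)=o(\Lambda).
\end{equation}
Along a subsequence, $e\,dx/\Lambda\rightharpoonup\mu$ and $Z_k\to Z_\infty\ni0$. We have $\mu(B_s)=\omega s^{n-2}$ for all $s$. Let $P$ be the linear span of $Z_\infty$. Apply \eqref{cone} at $0$, and at points converging to a basis of $P$ contained in $Z_\infty$. We obtain
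\begin{equation}\label{split}
\int_{B_s}\big(|\na_yu|^2+|z\cdot\na_zu|^2\big)=o(\Lambda)\quad\text{for all }s>0.
\end{equation}
Use \eqref{stat} with $X=\psi b$, where $b\in P$ and $\psi\in C^\infty_c(\R^n)$. It shows that $\mu$ is invariant under translations along $P$. Since $\mu(B_s)=\omega s^{n-2}$, this forces $\dim P\le n-2$.

The sequence is therefore without vortices. By Lemma \ref{ang} and \eqref{split}, $\mu$ vanishes outside $P$. Thus $\dim P=n-2$ and $\mu=\HH\res P$. By \eqref{mean}, $\mu$ is absolutely continuous outside $Z_\infty$, and so $Z_\infty=P$. Condition (i) of Proposition \ref{rigid} holds.

\smallskip
\emph{Step 3. We have $D(x_0,s_0)<L^{-13}$ for large $k$.} Otherwise, along a subsequence, let $(x_1,s_1)$ maximize
\[
D(x,s)\exp\big(-L^{-1/8}m(x,s)\big)
\]
among admissible pairs. The maximum is at least $L^{-13}$, while $D\le CL$. Hence $a:=D(x_1,s_1)\ge L^{-13}$ and $m(x_1,s_1)\le CL^{1/8}\log L=o(T)$.

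Consequently, pairs $(x,s)$ with $x\in Z$ at bounded hyperbolic distance from $(x_1,s_1)$ are admissible, and they satisfy $D(x,s)\le(1+o(1))a$. Together with Step 2, this shows that the blow-up at $(x_1,s_1)$ satisfies (i)--(iii) of Proposition \ref{rigid}. This is impossible.

\smallskip
\emph{Step 4. Conclusion.} Apply Lemma \ref{rays} to $U_k(x_0+s_0x/20)$, with $K=CL$. By Step 3,
\[
\Theta(x_0,s_0/40)\le CL^3L^{-13/4}\to0.
\]
This contradicts \eqref{range}.
\end{proof}

\begin{corollary}\label{low}
Under the assumptions of Proposition \ref{find}, $\liminf_k\Theta(0,R)/L_k\ge\kappa$. Moreover, for each $r>0$, the set $\{t\ge\delta_0\}$ meets $B_r$ for all large $k$.
\end{corollary}

\begin{proof}
Proposition \ref{find} applies to every subsequence. If $t<\delta_0$ in $B_r$, then the loops in its conclusion are contractible. This proves the second assertion.

For the first, consider the blow-up given by the proposition. Fix small $\lambda,\delta>0$. For $|y|^2<1-\lambda^2$, the disc $\{y\}\times\{\rho<\lambda\}$ lies in $B_1$. For large $k$, uniformly in $y$, its boundary loop is noncontractible, and $t<\delta$ on the part where $\rho\ge\lambda/2$. We claim that this disc carries an energy at least $(1-C\delta-o(1))\kappa L$. If its energy is at most $\kappa L$, Lemma \ref{discs} applies, because $|\log(\ve/s_k)|=(1-o(1))L$. One of the resulting discs has noncontractible boundary, and the claim follows.

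Integrate in $y$, and let $\lambda,\delta\to0$. We obtain $\liminf\Theta(x_k,s_k)/L\ge\kappa$ for the original maps. We conclude by \eqref{mono}, since $x_k\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r_0<1/4$ with $\theta_0(1-2r_0)^{2-n}<\kappa$. Apply Corollary \ref{low} in balls of radius $1-2r_0$. It shows that $Z\cap B_{2r_0}=\emptyset$ for all solutions as in the theorem, once $\ve$ is small. By \eqref{mean}, $e\le CE(B_1)+C\ve^{1/2}$ in $B_{r_0}$. This is the desired bound if $\Theta(0,1)\ge\eta_0$. Otherwise we use \eqref{small}.
\end{proof}

\subsection{A bound for the potential energy}

The covering argument below is of the type used in \cite{bbo,bos}.

\begin{lemma}\label{pot}
Let $u$ be a solution in $B_2$, with $\ve$ small, and set $m=E(B_2)/L$. Then
\[
\int_{B_1}V\le Cm\log(2+m)+C\ve^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $x\in B_1$. Suppose first that $\Theta(x,\ve^{1/16})\le\kappa L/4$. The rescaled Theorem \ref{main}, with $\theta_0=\kappa/2$, gives $e\le CL\ve^{-1/8}$ in the ball of radius $r_0\ve^{1/16}$ around $x$. Then $V(x)\le C\ve^{3/2}$, by \eqref{neg}.

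At any other point, $\Theta(x,1)/\Theta(x,\ve^{1/16})\le Cm$. Hence $r\,\p_r\Theta\le CL^{-1}\log(2+m)\,\Theta$ for some $r\in(\ve^{1/16},1)$. By \eqref{mono},
\[
\int_{B_r(x)}V\le CL^{-1}\log(2+m)\,E(B_r(x)).
\]
We sum these inequalities over a Besicovitch subcover.
\end{proof}

\subsection{Convergence of the energy}

\begin{proof}[Proof of Theorem \ref{conc}]
By \eqref{mono}, the density $\theta(x)=\lim_{r\to0}\mu(B_r(x))/(\omega r^{n-2})$ exists everywhere and is locally bounded. If $\theta(x)<\kappa$, Theorem \ref{main} gives $e\le CL$ near $x$, and then $\theta=0$ near $x$. So $\Sigma:=\{\theta>0\}=\{\theta\ge\kappa\}$ is closed and has finite $\HH$ measure. Outside $\Sigma$, $\mu$ has a locally bounded Lebesgue density $e_*$.

The measure $\mu\res\Sigma$ has density $\theta$ at $\HH$-almost every point of $\Sigma$. By Preiss's theorem \cite{pre}, a measure whose $(n-2)$-density exists and is positive and finite almost everywhere is rectifiable. This proves item 1.

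Outside $\Sigma$, $t\to0$ locally uniformly. By \eqref{mean}, every ball centered on $\Sigma$ meets the bad set for large $k$. By Corollary \ref{low}, it then also meets $\{t\ge\delta_0\}$. This proves item 2. Item 3 follows from Lemma \ref{pot}.

For item 4 we follow Ambrosio and Soner \cite{as}. Along a subsequence,
\[
L^{-1}(e\,\mathrm{Id}-\na u\otimes\na u)\,dx\rightharpoonup(\mathrm{Id}-S)\,\mu .
\]
The limit is divergence free by \eqref{stat}. We have $S\ge0$, and $\operatorname{tr}S=2$ by item 3. Blow up at a $\mu$-typical $x\in\Sigma$. The constant matrix $\mathrm{Id}-S(x)$, multiplied by $\HH\res T_x\Sigma$, is divergence free. So $S(x)$ is the identity on the normal plane. Being nonnegative with trace $2$, it is the projection onto that plane. Thus $(\Sigma,\theta)$ is stationary as soon as $(\mathrm{Id}-S)e_*\,dx$ is divergence free in $\O$. This is the case if $e_*=0$.

Let now $\N$ be a loop or a flat torus, and let $(\alpha^l)$ be a parallel orthonormal coframe. Locally in $\O\setminus\Sigma$, the forms $v^*\alpha^l$ are closed and are $O(\sqrt L)$. By \eqref{neg}, their divergence is $O(\ve^{5/8})$. Along a subsequence, $v^*\alpha^l/\sqrt L$ therefore converges locally uniformly to a closed and coclosed form $J^l\in L^2(\O)$. Since $\HH(\Sigma)<\infty$, the set $\Sigma$ has zero capacity. So $J^l$ is closed and coclosed in all of $\O$, hence smooth. Therefore
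\[
(\mathrm{Id}-S)e_*=\sum_l\big(\tfrac12|J^l|^2\,\mathrm{Id}-J^l\otimes J^l\big)
\]
is divergence free in $\O$.
\end{proof}

\subsection{Loop wells in star-shaped domains}

\begin{proof}[Proof of Theorem \ref{dir}]
We have $|u|\le R_0$ by \eqref{h4}. Assume that $\O$ is star-shaped about $0$, and let $\mathbf n$ be its outward normal. Pohozaev's identity gives
\[
\int_\O\Big[\frac{n-2}2|\na u|^2+nV\Big]+\frac12\int_{\p\O}(x\cdot\mathbf n)|\p_{\mathbf n}u|^2\le C\int_{\p\O}\big(|\na g|^2+V+|\na g||\p_{\mathbf n}u|\big).
\]
Since $x\cdot\mathbf n\ge c$ and $n\ge3$, we get $E(\O)\le CL$. So Theorem \ref{conc} applies along a subsequence, with $\kappa=\pi$.

\smallskip
\emph{Step 1. A weighted bound.} Set $Q=V+t|\na u|^2$. We have $t|\na u|^2\le CV+C\ve^2|\na u|^4$ and $\ve^2|\Delta u|^2\le CV$. We combine these with the Gagliardo-Nirenberg inequality and the rescaled Lemma \ref{pot}. If $B_{4r}(x)\subset\O$ and $r\ge\sqrt\ve$, then
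\[
\int_{B_{r/2}(x)}Q\le C\int_{B_r(x)}V+C\ve^2r^{n-4}\le C\log\Big(2+\frac1r\Big)\frac{E(B_{2r}(x))}L+Cr^{n-2}\Big(\frac\ve r\Big)^{3/2}.
\]
Multiply by $r$ and sum over a Whitney cover. In the remaining layer of width $C\sqrt\ve$, use $Q\le Ce$. This gives
\begin{equation}\label{wt}
\int_\O Q\,\dist(x,\p\O)\le C.
\end{equation}

\emph{Step 2. An approximate conservation law.} Let $\gamma:\mathbb S^1\to\N$ be an arc length parametrization, with unit tangent $\mathbf t$ and curvature vector $\mathbf k$. Take smooth maps $\Psi:\R^N\to\R^2$ and $Y:\R^N\to\R^N$ such that, in the $\delta_0$-neighborhood of $\N$,
\[
\Psi=\gamma^{-1}\circ\Pi,\qquad Y(q)=\big(1-(q-\Pi q)\cdot\mathbf k(\Pi q)\big)\,\mathbf t(\Pi q).
\]
Set $w=\Psi(u)$, $j=w\times\na w$ and $\hat\jmath=Y(u)\cdot\na u$. On $\N$ the matrix $DY$ is antisymmetric. Also $Y(u)\cdot\na W(u)=O(t^2)$, as in the proof of \eqref{tau}. Consequently
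\begin{equation}\label{cur}
|\div\hat\jmath\,|\le CQ,\qquad|j-\hat\jmath\,|\le Ct|\na u|,\qquad|dj|\le CQ.
\end{equation}
Since $\int_\O t|\na u|\le C\ve L$, estimate \eqref{wt} gives
\begin{equation}\label{grad}
\Big|\int_\O j\cdot\na\psi\Big|\le C\|\na\psi\|_\infty\quad\text{if }\psi=0\text{ on }\p\O.
\end{equation}

\emph{Step 3. The currents $j$ are bounded in $\mathcal D'(\O)$.} Extend $u$ to $2\O$ by $u(sx)=g(x)$, for $x\in\p\O$ and $1\le s\le2$. Then $w$ has GL energy $O(L)$ in $2\O$, and $\int_{2\O\setminus\O}|j|\le C$. By the theorem of Jerrard and Soner \cite{js}, this energy bound implies that the Jacobians $dj/2$ are bounded in the dual of $C^1_c(2\O)$.

Given $\Phi\in C_c^\infty(\O;\R^n)$, write $\Phi=\na\psi+\Phi'$, with $\psi=0$ on $\p\O$ and $\div\Phi'=0$. As $\O$ is star-shaped, the $(n-1)$-form dual to $\Phi'$ equals $d\beta$, with $\beta$ smooth on $\overline\O$. Extend $\beta$ with compact support in $2\O$. Then
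\[
\Big|\int_\O j\cdot\Phi'\Big|\le\Big|\int_{2\O}dj\wedge\beta\Big|+C_\Phi\int_{2\O\setminus\O}|j|\le C_\Phi.
\]
Together with \eqref{grad}, this proves the claim.

\smallskip
\emph{Step 4. Convergence.} By \eqref{wt} and \eqref{cur}, $dj$ and $\div\hat\jmath$ are bounded in $L^1_\loc$, and $j-\hat\jmath$ is bounded in $L^2_\loc$. By Step 3 and interior estimates for div-curl systems, $j$ is bounded in $L^p_\loc(\O)$ for $p<n/(n-1)$. The same is true of $\na u$, by \eqref{sig2} and the inequality $|\na u|\le C(|j|+|\na\sigma|+t|\na u|)$.

Locally in $\O\setminus\Sigma$, the form $j$ is closed and $|\div j|\le C\ve^{5/8}$. So $j$ is locally bounded there, and by \eqref{neg} so is $e$. Hence $e_*=0$. By Lemma \ref{off}, $\Delta u$ is locally bounded in $\O\setminus\Sigma$, which gives convergence in $C^{1,\alpha}_\loc$. The limit of $j$ is closed and coclosed there, and this means that $u_*$ is harmonic.
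\end{proof}

\subsection{A circular filament}

\begin{proof}[Proof of Theorem \ref{ring}]
Let $\N$ be the quotient of $\R\times\mathbb C$ by the group generated by
\[
(\xi,Y)\mapsto(\xi+1,-Y),\qquad(\xi,Y)\mapsto(\xi,Y+2),\qquad(\xi,Y)\mapsto(\xi,Y+2i),
\]
isometrically embedded in some $\R^N$. Then $\ell=1$. Let $\mathbb D$ be the unit disc. For a small $b>0$, define $g_\ve:\p\mathbb D\to\N$ by
\[
g_\ve(e^{i\vartheta})=\big[\vartheta/2\pi,\ b\sqrt L\,e^{i\vartheta/2}\big].
\]
For a large $R$, let $u_\ve$ minimize $\int_{\mathbb D}(1+\operatorname{Re}z/R)\,e$ with this boundary datum. By \eqref{h4} and truncation we may take $|u_\ve|\le R_0$. Elliptic estimates give $|\na u_\ve|\le C/\ve$ on $\overline{\mathbb D}$. In cylindrical coordinates, with $z=(r-R)+ix_3$, the map $u_\ve$ defines an axially symmetric solution of \eqref{EL} in a solid torus $\O$.

As a competitor, take $\rho e^{i\vartheta}\mapsto[\vartheta/2\pi,\,b\sqrt{L\rho}\,e^{i\vartheta/2}]$ for $\rho\ge\ve$, extended linearly along rays for $\rho<\ve$. Its unweighted energy is at most $(\kappa+\pi b^2/2)L+C$. Extend $u_\ve$ to $2\mathbb D$ by $g_\ve(z/|z|)$, at a cost of at most $C(1+b^2L)$. We fix $b$ and $R$ so that, for small $\ve$,
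\begin{equation}\label{32}
E_\ve(u_\ve;2\mathbb D)\le\tfrac32\kappa L.
\end{equation}

Apply Lemma \ref{discs} in $2\mathbb D$, with a small $\delta$. The outer loop is noncontractible. So, by \eqref{32}, exactly one of the discs has noncontractible boundary. Along a subsequence it shrinks to a point $a\in\overline{\mathbb D}$.

We claim that $|a|<1$. Suppose $|a|=1$, and fix $\rho_0\in(0,1/2)$. For $\rho\in(\rho_0,1/2)$ outside a set of measure $O(1/L)$, the circle $\p B_\rho(a)$ avoids all the discs and surrounds the distinguished one. It touches the circle $\{|z|=1+\rho\}$ at $(1+\rho)a$. We may redefine $v$ inside the other discs so that it is continuous and $\N$-valued there. Hence the images of the two circles are homotopic with fixed base point.

It follows that a lift of $v|_{\p B_\rho(a)}$ joins a point $(\xi,Y)$ to $(\xi+1,-Y)$, with $|Y|=b\sqrt L$. Its length is at least $2b\sqrt L$, and so $\int_{\p B_\rho(a)}e\ge cb^2L/\rho$. Integrating in $\rho$ and using \eqref{32} gives $cb^2\log(1/(2\rho_0))\le2\kappa$. This is false for small $\rho_0$, which proves the claim.

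The limit of the planar measures $e\,dz/L$ thus has an atom at $a\in\mathbb D$. The density of $\mu$ at a point of $\O$ is the mass of the corresponding atom. By Theorem \ref{conc}, each atom in $\mathbb D$ has mass at least $\kappa$. By \eqref{32} there is only one. So $\Sigma$ is the circle generated by $a$. Its first variation along a vector field equal to $x$ near $\Sigma$ is its mass, which is not zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{as} Ambrosio, L., Soner, H.M. (1997). A measure-theoretic approach to higher codimension mean curvature flows. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 25, 27--49.

\bibitem{bbh} Bethuel, F., Brezis, H., H\'elein, F. (1994). \emph{Ginzburg-Landau Vortices}. Birkh\"auser.

\bibitem{bbo} Bethuel, F., Brezis, H., Orlandi, G. (2001). Asymptotics for the Ginzburg-Landau equation in arbitrary dimensions. \emph{J. Funct. Anal.} 186, 432--520.

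\bibitem{bos} Bethuel, F., Orlandi, G., Smets, D. (2005). Improved estimates for the Ginzburg-Landau equation: the elliptic case. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 4, 319--355.

\bibitem{can} Canevari, G. (2017). Line defects in the small elastic constant limit of a three-dimensional Landau-de Gennes model. \emph{Arch. Ration. Mech. Anal.} 223, 591--676.

\bibitem{cfw} Canevari, G., Fu, H., Wang, W. (2026). Asymptotics of minimizers for Ginzburg-Landau-type functionals in high dimensions. arXiv:2605.04442.

\bibitem{co} Canevari, G., Orlandi, G. (2021). Topological singular set of vector-valued maps, II: $\Gamma$-convergence for Ginzburg-Landau type functionals. \emph{Arch. Ration. Mech. Anal.} 241, 1065--1135.

\bibitem{cs} Chen, Y., Struwe, M. (1989). Existence and partial regularity results for the heat flow for harmonic maps. \emph{Math. Z.} 201, 83--103.

\bibitem{jer} Jerrard, R.L. (1999). Lower bounds for generalized Ginzburg-Landau functionals. \emph{SIAM J. Math. Anal.} 30, 721--746.

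\bibitem{js} Jerrard, R.L., Soner, H.M. (2002). The Jacobian and the Ginzburg-Landau energy. \emph{Calc. Var. Partial Differential Equations} 14, 151--191.

\bibitem{lr} Lin, F.H., Rivi\`ere, T. (2001). A quantization property for static Ginzburg-Landau vortices. \emph{Comm. Pure Appl. Math.} 54, 206--228.

\bibitem{lw} Lin, F.H., Wang, C.Y. (1999). Harmonic and quasi-harmonic spheres. \emph{Comm. Anal. Geom.} 7, 397--429.

\bibitem{ms} Mironescu, P., Shafrir, I. (2017). Asymptotic behavior of critical points of an energy involving a loop-well potential. \emph{Comm. Partial Differential Equations} 42, 1837--1870.

\bibitem{mrv} Monteil, A., Rodiac, R., Van Schaftingen, J. (2021). Ginzburg-Landau relaxation for harmonic maps on planar domains into a general compact vacuum manifold. \emph{Arch. Ration. Mech. Anal.} 242, 875--935.

\bibitem{nv} Naber, A., Valtorta, D. (2024). Energy identity for stationary harmonic maps. arXiv:2401.02242.

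\bibitem{ps} Pigati, A., Stern, D. (2023). Quantization and non-quantization of energy for higher-dimensional Ginzburg-Landau vortices. \emph{Ars Inven. Anal.}; arXiv:2204.06491.

\bibitem{pre} Preiss, D. (1987). Geometry of measures in $\R^n$: distribution, rectifiability, and densities. \emph{Ann. of Math. (2)} 125, 537--643.

\bibitem{san} Sandier, E. (1998). Lower bounds for the energy of unit vector fields and applications. \emph{J. Funct. Anal.} 152, 379--403.

\bibitem{sch} Schoen, R. (1984). Analytic aspects of the harmonic map problem. In \emph{Seminar on Nonlinear Partial Differential Equations}, MSRI Publ. 2, Springer, 321--358.

\bibitem{sy} Schoen, R., Yau, S.T. (1979). Compact group actions and the topology of manifolds with non-positive curvature. \emph{Topology} 18, 361--380.

\end{thebibliography}

\end{document}
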